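# Sharp hard-wall asymptotics and the repulsion profile for the four-dimensional membrane model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kurt found the leading term, of order $(\log N)^2$, in the logarithm of the probability that the four-dimensional membrane model stays above a hard wall. We show that for every smooth wall the next term has order $\log N\log\log N$, with explicit bounds on its coefficient. For a class of regular walls, which includes all small balls and their small perturbations, we find this coefficient and a third term, of order $\log N\log\log\log N$, with error $O(\log N)$. For every smooth wall we also find the height of the conditioned field at each bulk site. This shows that the upper bound on the height expected by Kurt is false.

## 1. Introduction

Let $V=[-1,1]^4$, $V_N=NV\cap\mathbb Z^4$ and $\Delta_1g(v)=\sum_{w\sim v}(g(w)-g(v))$. The membrane model $\varphi$ of [K] vanishes outside $V_N$ and has Hamiltonian $\frac12\sum_v(\frac18\Delta_1\varphi_v)^2$. Put
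$$\gamma=8/\pi^2,\qquad X=\varphi/\sqrt\gamma,\qquad n=\log N .$$
Then $X$ has density proportional to $\exp(-\frac12\|X\|_N^2)$, where
$$\|g\|_N^2=\frac1{8\pi^2}\sum_{v\in\mathbb Z^4}(\Delta_1g(v))^2.$$

The *wall* $D\subset V^\circ$ is the closure of a nonempty open set with $C^\infty$ boundary. Let
$$D_N=ND\cap\mathbb Z^4,\qquad \Omega=\{\varphi_v\ge0\text{ for all }v\in D_N\},\qquad \mathbb P^+=\mathbb P(\,\cdot\mid\Omega).$$
Give $H_0^2(V)$, the closure of $C_c^\infty(V^\circ)$, the norm $\|g\|^2=(8\pi^2)^{-1}\int(\Delta g)^2$. Let $h$ minimize this norm subject to $h\ge1$ a.e. on $D$, and set
$$\kappa=\|h\|^2,\qquad \mu=(8\pi^2)^{-1}\Delta^2h.$$
Lemma 4 below shows that $h$ is continuous in $V^\circ$ and that $\mu$ is a positive measure on $D$.

### Previous results

Kurt [K] proved three results.

1. The maximum satisfies $\max X/n\to\sqrt8$ in probability.
2. The hard-wall probability satisfies $-\log\mathbb P(\Omega)=(4\kappa+o(1))n^2$. Here $4\kappa$ is her constant $8\gamma\mathcal C_V^2(D)$, when the continuum Laplacian in $\mathcal C_V^2$ carries the same factor $1/8$ as the discrete one.
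3. Under $\mathbb P^+$, macroscopic averages of $\varphi$ inside $D_N$ are at least $(2\sqrt{2\gamma}-o(1))n$. She stated that a matching upper bound is expected.

The first result has since been sharpened. Schweiger [S] proved convergence in law of the centred maximum, and Ge, Li and Zhao [GLZ] treated the extremal process. To my knowledge the second and third have not been improved.

The closest work concerns the planar Gaussian free field. There Fels, Louidor and Wu [FLW] improved the leading asymptotics of [BDG] by showing that the second term has order $\log N\log\log N$. They do not determine its coefficient. Sharp asymptotics are known on the tree, by work of Fels, Hartung and Louidor [FHL]. For stationary Gaussian fields with a spectral singularity, Feldheim, Feldheim and Muirhead [FFM] identified the macroscopic conditioned shape with an equilibrium potential.

### New results

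Throughout, $N$ is large. Constants may depend on $D$ but not on $N$.

**Theorem 1.** For every wall $D$,
$$4n-\Big(\frac{19}2-2\sqrt3\Big)\log n-\sqrt3\log\log n-C\ \le\ \frac{-\log\mathbb P(\Omega)}{\kappa n}\ \le\ 4n-\frac72\log n+C .$$

Lifting the field by its expected maximum would give the coefficient $3/2$ in front of $\log n$. That strategy is therefore never optimal at second order.

Call $D$ *regular* if the following two deterministic conditions hold.

* **(R1)** $h(x)-1\ge c\operatorname{dist}(x,\partial D)$ on $D$, for some $c>0$.
* **(R2)** $\mu$ is carried by $\partial D$ and has a density in $L^p(\partial D)$, for some $p>1$.

The density may be unbounded, and it may vanish on part of $\partial D$.

**Theorem 2.** (a) If $D$ is regular, then
$$-\log\mathbb P(\Omega)=\kappa\log N\left[4\log N-\Big(\frac{19}2-\frac8{\sqrt3}\Big)\log\log N-\sqrt3\,\log\log\log N+O(1)\right].$$

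(b) Let $z\in V^\circ$ and let $\overline B$ be the closed unit ball. The wall $z+rF(\overline B)$ is regular for all sufficiently small $r>0$ and all diffeomorphisms $F$ in a $C^\infty$ neighbourhood of the identity.

I do not know whether every smooth wall is regular. The last theorem needs no regularity.

**Theorem 3.** For every wall $D$, uniformly for $v/N$ in a compact subset of $V^\circ$,
$$\mathbb E^+\varphi_v=2\sqrt{2\gamma}\;h(v/N)\log N+O\big(\sqrt{\log N}\,\log\log N\big),$$
and
$$\mathbb P^+(|\varphi_v-\mathbb E^+\varphi_v|\ge s)\le2e^{-s^2/(2\gamma n+C)}\qquad(s\ge0).$$
Moreover, $\max_Dh>1$.

Thus every wall contains a macroscopic box on which the average of $\varphi$ exceeds $(2\sqrt{2\gamma}+\eta)\log N$, for some $\eta>0$, with $\mathbb P^+$-probability tending to one. The upper bound expected after [K, Proposition 1.4] fails for every wall.

### The mechanism

The following picture explains Theorem 2 but is not used in the proofs. The conditioned field is lifted by about $th$, with $t\asymp n$. By (R1), it feels the wall only in a boundary layer of thickness $N/n$. Lowering $t$ by one saves energy of order $n$. This pays for controlling the field's averages on about $n$ boundary patches, each of side $Nn^{-1/3}$.

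So $t$ should be the maximum of a log-correlated field on a slab of dimensions $(Nn^{-1/3})^3\times(N/n)$. Such a slab branches three-dimensionally at large scales and four-dimensionally at small scales. The Bramson correction for the three-dimensional part is the triple logarithm.

## 2. Tools

"In the bulk" means in $N$ times a fixed compact subset of $V^\circ$. For a lattice cube $Q$, let $G_Q$ be the covariance of the model on $Q$, normalized like $X$. Write $G_N=G_{V_N}$. For $K,T\ge1$ put
$$m_d(K)=\sqrt{2d}\log K-\frac3{2\sqrt{2d}}\log(1+\log K),\qquad M(K,T)=m_3(K)+m_4(T).$$

**Green's function.** By [S, Theorem 1.4, (A.1′)], with $d(\cdot)$ the distance to the boundary of $Q$,
$$G_Q(v,w)=\log\Big(2+\frac{\max(d(v),d(w))}{1+|v-w|}\Big)+O(1).$$
In particular $G_Q\ge-C$. If $Q$ has side $L$ and $d(v)\ge\delta L$, then
$$G_Q(v,w)=\log\frac L{1+|v-w|}+O_\delta(1),\qquad w\in Q. \tag{1}$$
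Let $A_R$ be the average of $X$ over a bulk cube $R$ of side $L$. Averaging (1) gives, for bulk sites $v,w$ within distance $O(L)$ of $R$,
$$\operatorname{Cov}(X_v-A_R,X_w-A_R)=\log\frac L{1+|v-w|}+O(1). \tag{2}$$

For every linear functional $\lambda$,
$$\operatorname{Var}\lambda(X)=\sup\{\lambda(g)^2:\ \|g\|_N\le1,\ g=0\text{ off }V_N\}. \tag{3}$$
Summation by parts gives $8\pi^2\|g\|_N^2=\|\nabla^2g\|_{\ell^2}^2$, where $\nabla$ is the forward difference gradient.

**Markov property.** Let $Q_j\subset V_N$ be cubes at mutual distance greater than $2$. Let $\Pi g$ equal $g$ outside these cubes and be discretely biharmonic inside them. Then $X=\Pi X+\sum_j\Psi_j$, where the summands are independent and $\Psi_j$ has covariance $G_{Q_j}$.

**Expected maxima** [DRZ, Theorem 1.2]. A centred Gaussian field on $\{0,\dots,L-1\}^d$ with covariance $\log\frac L{1+|v-w|}+O(1)$ has expected maximum $m_d(L)+O(1)$. Such fields exist: take the covariance $\int_1^L\prod_i(1-|v_i-w_i|/s)_+\,ds/s$.

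**Branching random walk** [M, Proposition 2.1]. Let $(Y_a)$ be generation $k$ of a $2^d$-ary branching random walk with independent $N(0,\log2)$ steps. For $\theta>\sqrt{2d}$, uniformly in $k$ and $s\ge0$,
$$\mathbb P\Big(\sum_ae^{\theta(Y_a-m_d(2^k))}\ge e^{\theta s}\Big)\le C(1+s)e^{-\sqrt{2d}\,s}. \tag{4}$$
The same bound follows for $\mathbb P(\max_aY_a\ge m_d(2^k)+s)$.

**Gaussian inequalities.** We use the Slepian and Sudakov–Fernique comparisons, and the following three results.

* *Gaussian correlation inequality* [R]. For a centred Gaussian vector, the probability of an intersection of symmetric convex events is at least the product of their probabilities.
* *Ehrhard's inequality* [E]. For a Gaussian vector $W$, the function $s\mapsto\mathcal N^{-1}(\mathbb P(\max W\le s))$ is concave. Here $\mathcal N$ is the standard normal distribution function.
* *Brascamp–Lieb inequality* [BL]. Since $\Omega$ is convex, the variance bound applied to exponential tilts of $\mathbb P^+$ gives, for linear $\lambda$,
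$$\mathbb E^+e^{\lambda(X)-\mathbb E^+\lambda(X)}\le e^{\operatorname{Var}\lambda(X)/2}. \tag{5}$$

Variances always refer to the unconditioned law.

## 3. The equilibrium potential

The Green's function of $\|\cdot\|$ is $G(x,y)=-\log|x-y|+H(x,y)$, with $H$ smooth on $V^\circ\times V^\circ$. The energy of a measure $\nu$ is $\mathcal E(\nu)=\iint G\,d\nu\,d\nu=\|G\nu\|^2$.

Fix $r_0>0$ such that every point of $D$ lies on the boundary of a ball of radius $r_0$ contained in $D$. The next lemma is a version of the $C^{1,1}$ estimates of Frehse and Schild for biharmonic obstacle problems (see [DH]).

**Lemma 4.** The distribution $\mu$ is a positive measure on $D$ of mass $\kappa$. We have $h=G\mu\ge1$ on $D$ and $h=1$ on $\operatorname{supp}\mu$. Moreover,
$$\sup_x\int|x-z|^{-2}d\mu(z)<\infty. \tag{6}$$
Consequently $\mu(B(x,r))\le Cr^2$ and $h\in C^{1,1}_{\rm loc}(V^\circ)$.

*Proof.* Let $\nu$ maximize $2\nu(D)-\mathcal E(\nu)$ among positive measures on $D$. It exists by compactness and lower semicontinuity.

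First variations show that $G\nu\ge1$ almost everywhere for every finite-energy measure on $D$, and that $\mathcal E(\nu)=\nu(D)$. So $G\nu=1$ $\nu$-a.e. By lower semicontinuity, $G\nu\le1$ on $\operatorname{supp}\nu$.

Fix $y\in\operatorname{supp}\nu$ and a sphere $S\subset D$ of radius $r_0$ through $y$. Define $U_\epsilon$ like $G\nu$, with $-\log|x-z|$ replaced by $-\frac12\log(|x-z|^2+\epsilon^2)$. The Laplacian of this kernel along any three-dimensional plane is at most $-(|x-z|^2+\epsilon^2)^{-1}$. Absorbing the curvature term and the contribution of $H$, we get
$$\Delta_SU_\epsilon\le-\tfrac12I_\epsilon+C_0,\qquad I_\epsilon(x)=\int\frac{d\nu(z)}{|x-z|^2+\epsilon^2},$$
with $C_0$ independent of $y$ and $\epsilon$.

Suppose $I_0(y)>2C_0+2$. The continuous functions $I_\epsilon$ increase to $I_0$ as $\epsilon\downarrow0$. So on some fixed cap of $S$ centred at $y$ we have $\Delta_SU_\epsilon\le-1$ for all small $\epsilon$. Then $U_\epsilon(y)$ exceeds the average of $U_\epsilon$ over the boundary of the cap by a fixed positive amount. Uniform measure on that boundary has finite energy. Letting $\epsilon\downarrow0$ gives $G\nu(y)>1$, a contradiction.

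For arbitrary $x$, a nearest point $y\in\operatorname{supp}\nu$ satisfies $I_0(x)\le4I_0(y)$. This proves (6) for $\nu$. Hence $G\nu\in C^{1,1}_{\rm loc}$, and $G\nu\ge1$ everywhere on $D$.

It remains to show $G\nu=h$. Form $\nu_\delta$ by moving each point by $O(\delta)$ and spreading its mass uniformly over a ball of radius $\delta$ inside $D$. These measures also give mass $O(r^2)$ to balls of radius $r$, so their energies are bounded and $G\nu_\delta\rightharpoonup G\nu$. If $g\in H_0^2(V)$ and $g\ge1$ a.e. on $D$, then
$$\langle g,G\nu\rangle=\lim_{\delta\to0}\int g\,d\nu_\delta\ge\nu(D)=\|G\nu\|^2 .$$
Thus $G\nu$ is the minimizer $h$, and $\nu=\mu$. ∎

The last step also proves a criterion used below. Suppose a positive measure on $D$ gives mass $O(r^2)$ to balls, and its potential is at least $1$ on $D$ and equal to $1$ on its support. Then that measure is $\mu$.

**Lemma 5.** For every wall, $\max_Dh>1$.

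*Proof.* Suppose $h\equiv1$ on $D$. Outside $D$, the function $h$ is biharmonic, with $h=1$ and $\nabla h=0$ on $\partial D$. By elliptic regularity it is smooth up to $\partial D$ from outside.

Since $\Delta^2h$ is a measure, $\Delta h$ has no jump across $\partial D$. So the exterior Hessian vanishes on $\partial D$, and $|h-1|\le C\operatorname{dist}(\cdot,D)^3$ near $D$.

Extend $h$ by zero, and put $h_\lambda(x)=h(\lambda x)$ for $\lambda>1$. Then $h_\lambda\in H_0^2(V)$, and $\|h_\lambda\|=\|h\|$ because the dimension is four. Therefore
$$\|h_\lambda-h\|^2=2\int(1-h(\lambda y))\,d\mu(y)=O((\lambda-1)^3).$$
Dividing by $(\lambda-1)^2$ and letting $\lambda\downarrow1$ gives $x\cdot\nabla h=0$ on $\mathbb R^4$. Since $h$ has compact support, $h=0$. This is a contradiction. ∎

### Regular walls

We use a standard fact about pseudodifferential operators [St, Chapter VI]. On a compact three-manifold, consider a kernel $k$ that is smooth off the diagonal and satisfies, in charts,
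$$|\partial_x^\alpha\partial_z^\beta k(x,x+z)|\le C_{\alpha\beta}|z|^{-|\beta|}. \tag{7}$$
It defines an operator of order $-3$. This operator maps $W^{s,p}$ to $W^{s+3,p}$ for $1<p<\infty$, with norm controlled by finitely many $C_{\alpha\beta}$.

The localized kernel $-\log|z|$ on $\mathbb R^3$ also has order $-3$. For a smooth embedding $\psi$, the kernel $\log(|\psi(x+z)-\psi(x)|/|z|)$ satisfies (7). Hence $G$, restricted to $\partial D$, has order $-3$.

**Lemma 6.** Assume (R2), and put
$$\Lambda(y)=1+\sup_{r>0}r^{-3}\Big(\mu(B(y,r))+\sup_{\partial D\cap B(y,r)}(h-1)\Big).$$
Then $\int\log\Lambda\,d\mu<\infty$.

*Proof.* Let $\zeta\in L^p$ be the density of $\mu$, where we may take $p<\infty$. By the preceding fact, $w=(h-1)|_{\partial D}$ belongs to $W^{3,p}$. Work in charts, and let $\mathcal M$ be the Hardy–Littlewood maximal operator.

Almost every $y\in\{w=0\}$ is a Lebesgue point of $w$, $\nabla w$ and $\nabla^2w$ at which all three vanish. At such a point, apply the Poincaré inequality on dyadically shrinking balls. Successively for $k=2,1,0$, this bounds the average of $|\nabla^kw|$ on $B(y,r)$ by $Cr^{3-k}\mathcal M(|\nabla^3w|)(y)$.

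The three-dimensional embedding $W^{3,1}\subset L^\infty$ then gives $\sup_{B(y,r)}w\le Cr^3\mathcal M(|\nabla^3w|)(y)$ for small $r$. Thus, $\mu$-almost everywhere,
$$\Lambda\le C\big(1+\mathcal M\zeta+\mathcal M(|\nabla^3w|)\big).$$
The right side is in $L^p$, so its logarithm is in every $L^q$ with $q<\infty$. Hölder's inequality finishes the proof. ∎

**Proof of Theorem 2(b).** We have $\Delta_xG(x,y)=-2|x-y|^{-2}+O(1)$. For small $r$ this is at most $-1$ on $D\times D$. So $\Delta h\le-\kappa$ in $D^\circ$, while $h\ge1$ on $\partial D$. The maximum principle and Hopf's lemma give (R1).

Let $d\omega$ be the uniform probability measure on $S^3$, and let $T_0$ have kernel $-\log|\omega-\omega'|$. If $\vartheta$ is the angle between $\omega$ and $\omega'$, this kernel equals $\sum_{k\ge1}k^{-1}\cos k\vartheta$. Its eigenvalue on spherical harmonics of degree $l\ge1$ is therefore
$$\frac2{\pi(l+1)}\int_0^\pi\sum_{k\ge1}\frac{\cos k\vartheta}k\,\sin((l+1)\vartheta)\sin\vartheta\,d\vartheta=\frac1{l(l+1)(l+2)}.$$
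So $T_0$ is an isomorphism between the mean-zero subspaces of $H^2(S^3)$ and $H^5(S^3)$.

For mean-zero $\zeta$, let $\nu$ be the image of $(1+\zeta)d\omega$ under $\omega\mapsto z+rF(\omega)$. Up to an additive constant, its potential on $\partial D$ is $(T_0+T_1)(1+\zeta)$, where $T_1$ has kernel
$$-\log\frac{|F(\omega)-F(\omega')|}{|\omega-\omega'|}+H(z+rF(\omega),z+rF(\omega'))-H(z,z).$$
By (7), $\|T_1\|_{H^2\to H^5}\to0$ as $r\to0$ and $F\to\mathrm{id}$.

A Neumann series gives a mean-zero $\zeta$, small in $H^2(S^3)\subset C(S^3)$, for which $G\nu$ is constant on $\partial D$. Then $\nu$ is a probability measure with bounded density, and the constant is $\mathcal E(\nu)>0$. Since $G\nu$ is superharmonic in $D^\circ$, it is at least $\mathcal E(\nu)$ on $D$. The criterion after Lemma 4 gives $\mu=\nu/\mathcal E(\nu)$, which proves (R2). ∎

### Discretization

Put $\epsilon=n^{-4}$, and let $k_\epsilon$ be a standard mollifier supported in $B(0,\epsilon)$. For a lattice function $g$, let $\bar g$ equal $g(v)$ on the cell of side $1/N$ centred at $v/N$.

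For a measure $\nu$ on $D$, define a lattice measure by $\nu^N(g)=\int k_\epsilon*\bar g\,d\nu$. This operation preserves mass and moves it by at most $2\epsilon$ in macroscopic units. Set
$$u=G_N\mu^N,\qquad\text{so that}\qquad\mu^N(g)=\langle u,g\rangle_N.$$

**Lemma 7.** We have $\|u\|_N^2=\kappa+O(n^{-4})$. In the bulk, $u(v)=h(v/N)+O(1/n)$.

*Proof.* Let $g$ vanish off $V_N$, and put $\tilde g=k_\epsilon*\bar g$ and $\lambda=1+2\epsilon$. Then $\tilde g\in H^2_0(\lambda V)$.

The finite-difference Laplacian of $\tilde g$ with mesh $1/N$ is $k_\epsilon*(N^2\overline{\Delta_1g})$. By Taylor's formula it differs from $\Delta\tilde g$ in $L^2$ by at most $CN^{-2}\epsilon^{-4}\|\bar g\|_{L^2}$. The Young and Poincaré inequalities give $\|\tilde g\|\le(1+C\epsilon)\|g\|_N$.

The image of $\mu$ under $y\mapsto y/\lambda$ has energy $\kappa+O(\epsilon)$, since $H$ is smooth. Pairing it with $\tilde g(\lambda\,\cdot)$ gives $\mu^N(g)^2\le(\kappa+C\epsilon)\|g\|_N^2$. Thus $\|u\|_N^2\le\kappa+C\epsilon$.

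Next let $h^\epsilon=k_\epsilon*h(\lambda\,\cdot)\in C_c^\infty(V^\circ)$. Its norm is at most $\|h\|$. It is within $O(\epsilon)$ of $h$ on compact subsets of $V^\circ$, and its derivatives of order at most four are $O(n^C)$. So $h_N(v)=h^\epsilon(v/N)$ satisfies
$$\|h_N\|_N^2\le\kappa+C\epsilon,\qquad\langle u,h_N\rangle_N=\kappa+O(\epsilon).$$
Expanding the square gives both $\|u-h_N\|_N^2\le C\epsilon$ and $\|u\|_N^2\ge\kappa-C\epsilon$. By (1) and (3), $|u(v)-h_N(v)|\le C\sqrt{n\epsilon}$. ∎

## 4. The maximum over a slab

Fix $A\ge1$. A *$(K,T)$-slab* is a set
$$S=\mathbb Z^4\cap F\big([0,KT)^3\times[0,T)\big),$$
where $F$ is an $A$-bi-Lipschitz map into $\mathbb R^4$. The comparisons in the next proof follow the method of [DRZ].

**Lemma 8.** Let $W$ be a centred Gaussian field on a subset of a $(K,T)$-slab $S$, with
$$\Big|\operatorname{Cov}(W_v,W_w)-\log\frac{KT}{1+|v-w|}\Big|\le A.$$
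The following hold for $s\ge0$, with constants depending only on $A$.

(a) $\mathbb P(\max W\ge M(K,T)+s)\le Ce^{-s}$.

(b) If $W$ is defined on all of $S$ and $K,T\ge C$, then $\mathbb P(\max W\le M(K,T)-s)\le Ce^{-cs^2}$.

*Proof.* After changing $A$, we may assume that $K$ and $T$ are powers of two. Let $q$ be a large power of two, depending only on $A$.

(a) Attach an independent $N(0,\log2)$ variable to every dyadic cube of $\mathbb Z^4$ of side less than $qKT$. For a lattice point $x\in[0,qKT)^3\times[0,qT)$, let $W'_x$ be the sum over the cubes containing $x$. Then
$$\operatorname{Var}W'_x=\log(qKT),\qquad\mathbb E(W'_x-W'_y)^2\ge2\log|x-y|_\infty.$$

Let $Z$ be an independent standard normal variable. Choose $b_v\ge0$ with $\operatorname{Var}(W_v+b_vZ)=\log(qKT)$. Since $(b_v-b_w)^2\le|b_v^2-b_w^2|\le2A$, this field has increment variances at most $2\log(1+|v-w|)+6A$.

For large $q$, these are at most the increment variances of $W'$ at the points $\lfloor qF^{-1}(v)\rfloor$. Slepian's lemma, together with $\mathbb P(Z\ge0)=1/2$, gives
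$$\mathbb P(\max W\ge x)\le2\,\mathbb P(\max W'\ge x).$$

The tree defining $W'$ is $8$-ary for $\log_2K$ generations and then $16$-ary for $\log_2(qT)$ generations. Hence
$$\max W'=m_4(qT)+\max_a(Y_a+\xi_a),$$
where $Y$ is the $8$-ary walk and the $\xi_a$ are independent centred maxima of $16$-ary walks.

Take $\theta=5/2$, which lies between $\sqrt6$ and $\sqrt8$. By (4) with $d=4$, we have $\mathbb P(\xi_a\ge x)\le Ce^{-\theta x}$ for all real $x$. Put $\mathcal Z=\sum_ae^{\theta(Y_a-m_3(K))}$. A union bound conditional on $Y$, followed by (4) with $d=3$, gives
$$\mathbb P\big(\max_a(Y_a+\xi_a)\ge m_3(K)+s\big)\le\mathbb P(\mathcal Z\ge e^{\theta s/2})+Ce^{-\theta s/2}\le Ce^{-s}.$$

(b) For $a\in\{0,\dots,K/2-1\}^3$ and $b\in\{0,\dots,T/(2q)-1\}^4$, let $v(a,b)$ be a lattice point nearest to
$$F\big(2T(a,0)+\tfrac T4(1,1,1,1)+qb\big).$$
It belongs to $S$ for large $T$, because the argument of $F$ is at distance at least $T/4$ from the boundary of its domain.

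The increment variances of $W_{v(a,b)}$ are at least $2\log(q|b-b'|)-C$ when $a=a'$ and $b\ne b'$. They are at least $2\log(T|a-a'|)-C$ when $a\ne a'$.

Take independent log-correlated fields $Y$ and $Z^a$ on the two index boxes, as in Section 2. The corresponding increment variances of $Y_a+Z^a_b$ are at most $2\log|b-b'|+C$ and $2\log(T|a-a'|/q)+C$. These constants do not depend on $q$. For large $q$, Sudakov–Fernique gives
$$\mathbb E\max W\ge\mathbb E\max Y+\mathbb E\max Z^0\ge M(K,T)-C.$$

Together with (a), this yields $\mathbb E|\max W-M|\le C$, where $M=M(K,T)$. So for some $C_1$, the distribution function of $\max W$ is at most $1/4$ at $M-C_1$ and at least $3/4$ at $M+C_1$. Ehrhard's concavity then gives $\mathcal N^{-1}(\mathbb P(\max W\le M-s))\le-cs$ for $s\ge C_1$. ∎

## 5. Lower bound on the probability

Define $t_N>0$ by
$$\mathbb P(\Omega)=e^{-\kappa t_N^2/2},$$
and consider the symmetric convex set
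$$\mathcal K_t=\{g:\ |g(v)|\le t\,u(v)\text{ for all }v\in D_N\}.$$

**Proposition 9.** For a sufficiently large constant $C_2$, we have $\mathbb P(X\in\mathcal K_t)\ge e^{-Cn}$ and $t_N\le t+C$ in both of the following cases:

(i) $D$ is any wall and $t=m_4(Nn^{-1/4})+C_2$;

(ii) $D$ satisfies (R1) and $t=M(n^{2/3},N/n)+C_2$.

*Proof.* Put $d=4$ in case (i) and $d=3$ in case (ii). Choose $r=2^{-k}\asymp n^{-1/d}$. Let $\mathcal Q$ consist of the dyadic cubes of side $r$ that meet $D$ in case (i), or that meet the $r$-neighbourhood of $\partial D$ in case (ii). Then $|\mathcal Q|\le Cn$. Write $A_Q$ for the average of $X$ on $NQ$.

*Step 1: averages.* We use the usual chaining argument for small-ball probabilities. Fix $j_0$ so that the ancestors of side $2^{-j_0}$ of these cubes lie in a compact subset of $V^\circ$. For $j_0\le j\le k$ there are $O(2^{dj})$ ancestors of side $2^{-j}$.

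To each such cube associate the difference between its average and its parent's average, or just its average if $j=j_0$. By (1), these variables have bounded variance. Require each variable at level $j$ to have modulus at most $2^{-(k-j+1)}$. The correlation inequality gives
$$\mathbb P(|A_Q|\le1\text{ for all }Q\in\mathcal Q)\ge\exp\Big(-C\sum_{j\le k}2^{dj}(1+k-j)\Big)\ge e^{-Cn}.$$

*Step 2: fluctuations in one cube.* We claim that for each $Q\in\mathcal Q$,
$$\mathbb P\big(|X_v-A_Q|\le t\,u(v)-1\text{ for all }v\in D_N\cap NQ\big)\ge\tfrac12. \tag{8}$$
In case (i), Lemma 7 gives $tu\ge t-C$ on $D_N$. So (8) follows from (2) and Lemma 8(a) with $K=1$.

In case (ii), split $D_N\cap NQ$ into the layers
$$j/n\le\operatorname{dist}(v/N,\partial D)<(j+1)/n,\qquad j\ge0.$$
Normal coordinates show that each layer lies in an $(n^{2/3},N/n)$-slab, with a uniform constant $A$. On layer $j$, (R1) and Lemma 7 give $tu\ge t-C+cj$. By (2) and Lemma 8(a), the event in (8) fails with probability at most $C\sum_je^{-C_2-cj}$. This is at most $1/2$ for large $C_2$.

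*Step 3: remaining sites.* In case (ii), the sites of $D_N$ not covered by these cubes satisfy $tu(v)\ge\sqrt8\,n+cn^{2/3}$. Since $\operatorname{Var}X_v\le n+C$, a union bound gives $|X_v|\le tu(v)$ at all of them with probability at least $1/2$.

All the events in Steps 1–3 are symmetric and convex. The correlation inequality gives $\mathbb P(X\in\mathcal K_t)\ge e^{-Cn}$.

Finally, $tu+\mathcal K_t\subset\Omega$. The Cameron–Martin formula, symmetry and Jensen's inequality give
$$\mathbb P(\Omega)\ge e^{-t^2\|u\|_N^2/2}\,\mathbb P(X\in\mathcal K_t)\ge e^{-\kappa t^2/2-Cn}.$$
Since $t\asymp n$, this implies $t_N\le t+C$. ∎

## 6. Upper bound on the probability

**Proposition 10.** For every wall, $t_N\ge M(n^{1/2},N/n)-C$. For every regular wall, $t_N\ge M(n^{2/3},N/n)-C$.

We will replace $\mu$ by a weighted sum of point masses, placed where independent local fields are lowest. The main task is to choose the weights so that the variance increases by only $O(1/n)$, wherever these points fall.

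### 6.1. A local scale

For $y\in\operatorname{supp}\mu$, choose a hypersurface $\Sigma_y$ through $y$ and a radius $\ell(y)$ as follows.

* *General case.* Let $\Sigma_y$ be a sphere of radius $r_0$ bounding a ball in $D$, and let $\ell(y)=n^{-1/2}$.
* *Regular case.* Let $\Sigma_y=\partial D$. Let $\ell(y)$ be the largest $r\le n^{-1/3}$ such that $\mu(B(y,r))\le1/n$ and $h\le1+1/n$ on $\partial D\cap B(y,r)$. Balls are open.

In both cases the following hold.

* **(S1)** $\ell$ is $1$-Lipschitz and $cn^{-1/2}\le\ell\le n^{-1/3}$.
* **(S2)** $\mu(B(y,\ell(y)))\le C/n$, and $h\le1+C/n$ on $\Sigma_y\cap B(y,\ell(y))$.
* **(S3)** Inside $B(y,\ell(y))$, both $\Sigma_y$ and $\operatorname{supp}\mu$ lie within $Cn^{-1/2}$ of the tangent hyperplane to $\Sigma_y$ at $y$.
* **(S4)** $\iint\log_+(\ell(y)/|x-y|)\,d\mu(x)\,d\mu(y)\le C/n$.

To check these, note that $h|_{\Sigma_y}$ has a minimum at $y$. By Lemma 4, $h(x)\le1+C|x-y|^2$ on $\Sigma_y$ and $\mu(B(y,r))\le Cr^2$. This gives (S2) and the lower bound in (S1). The Lipschitz property holds because the conditions defining $\ell$ pass to any ball contained in $B(y,r)$. Property (S3) is trivial in the general case. In the regular case the distance in question is $O(\ell^2)=O(n^{-2/3})$.

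The inner integral in (S4) equals $\int_0^{\ell(y)}\mu(B(y,s))\,ds/s$. In the general case it is $O(1/n)$. In the regular case $\mu(B(y,s))\le\min(1/n,\Lambda(y)s^3)$ for $s\le\ell(y)$. The integral is then at most $(1+\log\Lambda(y))/n$, and Lemma 6 gives (S4).

In the regular case we also have $\ell\ge(n\Lambda)^{-1/3}$. So Lemma 6 gives
$$\kappa^{-1}\int m_3(n\ell)\,d\mu\ge m_3(n^{2/3})-C.$$
Both parts of Proposition 10 therefore follow from
$$t_N\ge m_4(N/n)+\kappa^{-1}\int m_3(n\ell)\,d\mu-C. \tag{9}$$

### 6.2. Cells, cubes and slabs

Put $r(y)=\ell(y)/1000$. Choose a maximal family of points $y_i\in\operatorname{supp}\mu$ for which the balls $B(y_i,r_i/3)$ are disjoint, where $r_i=r(y_i)$. By (S1), the balls $B(y_i,r_i)$ cover $\operatorname{supp}\mu$. Also by (S1), each $B(y_i,100r_i)$ meets only boundedly many of the others, and these have comparable radii.

Use a Borel partition to write $\mu=\sum_i\mu_i$, with $\mu_i$ carried by $B(y_i,r_i)$. Discard the zero terms. The masses $a_i=\mu_i(D)$ satisfy
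$$a_i\le C/n,\qquad\sum_ia_i=\kappa. \tag{10}$$

Identify the tangent hyperplane at $y_i$ with $\mathbb R^3$, with origin $y_i$. Near $y_i$, the surface $\Sigma_{y_i}$ is a graph over it. For each sign vector $e\in\{\pm1\}^3$, choose a point $z_{ie}$ of this graph lying over $3r_ie+[-r_i,r_i]^3$.

For a small constant $\eta\in(0,1/2)$, we can arrange that all the balls $B(z_{ie},\eta r_i)$ are disjoint. To do so, choose the points one at a time. Only boundedly many earlier choices matter, and they exclude an area $O(\eta^3r_i^3)$ from a set of area at least $8r_i^3$.

Write $j=(i,e)$. Let $Q_j$ be the lattice cube of half-side $\lfloor\eta r_iN/4\rfloor$ centred at a lattice point nearest to $Nz_j$. These cubes are at mutual distance greater than $2$. Use them in the Markov decomposition
$$X=\Phi+\sum_j\Psi_j,\qquad\Phi=\Pi X.$$

Take the patch of $\Sigma_{y_i}$ lying over the cube of side $\eta r_i/100$ centred at the projection of $z_j$. Let $S_j$ consist of the lattice points $v$ such that $v/N$ lies on an inward normal to this patch, at depth in $[1/n,2/n)$.

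Then $S_j\subset D_N$ is an $(nr_i,N/n)$-slab with a uniform constant $A$. Since $r_i\gg1/n$, it lies in the middle half of $Q_j$. By (S2), the Lipschitz continuity of $h$ and Lemma 7,
$$u\le1+C/n\ \text{ on }S_j,\qquad\mu^N(Q_j)\le C/n. \tag{11}$$

### 6.3. The variance estimate

**Lemma 11.** For every deterministic choice of points $x_j\in S_j$, there are weights $w_j\ge0$ such that
$$\sum_ew_{ie}=a_i\quad\text{for all }i,\qquad\operatorname{Var}\Big(\sum_jw_j\Phi(x_j)\Big)\le\kappa+\frac Cn.$$
The constant does not depend on the points.

*Proof.* *Step 1: the weights.* The tangential coordinates of $x_{ie}/N$ have sign pattern $e$ and moduli at least $r_i$. The convex hull of these eight projections contains $[-r_i,r_i]^3$. Indeed, any linear functional, evaluated at the point with matching signs, is at least its maximum on that cube.

So we can choose $w_{ie}\ge0$, with sum $a_i$, for which $\sum_ew_{ie}\delta_{x_{ie}/N}$ and $\mu_i$ have the same tangential barycentre. By (S3), their full barycentres differ by $O(n^{-1/2})$.

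Define
$$\lambda_i(g)=\sum_ew_{ie}\,\Pi g(x_{ie})-\mu_i^N(g).$$
This functional depends only on the values of $g$ in $NB(y_i,8r_i)$. Since $\Pi$ preserves affine functions,
$$|\lambda_i(P)|\le Ca_in^{-1/2}N|\nabla P|\qquad\text{for affine }P. \tag{12}$$

*Step 2: the individual errors.* Let $R_i$ be a lattice cube of half-side $\lfloor20r_iN\rfloor$ about $Ny_i$, and put $A_i=A_{R_i}$. For $x\in S_{ie}$,
$$\operatorname{Var}(\Phi(x)-A_i)=\operatorname{Var}(X_x-A_i)-G_{Q_{ie}}(x,x)+2\operatorname{Cov}(A_i,\Psi_{ie}(x))\le C.$$
Indeed, by (1) and (2), the first two quantities on the right both equal $\log(r_iN)+O(1)$. The covariance is an average of $G_{Q_{ie}}(x,\cdot)$ over $R_i$, so it is $O(1)$.

Also by (2),
$$\operatorname{Var}\big(\mu_i^N(X)-a_iA_i\big)\le Ca_i^2+\iint\log_+\frac{r_i}{|x-y|}\,d\mu_i(x)\,d\mu_i(y).$$
Here mollification increases the logarithmic kernel by at most a constant. For $|x-y|\ge8\epsilon$, it changes distances by a bounded factor. For $|x-y|<8\epsilon$, the averaged kernel is at most $\log(r_i/\epsilon)+C$.

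Combining these bounds with (10) and (S4) gives
$$\sum_i\operatorname{Var}\lambda_i(X)\le C/n. \tag{13}$$

*Step 3: summing the errors.* Let $g$ vanish off $V_N$, with $\|g\|_N\le1$. Choose an affine $P_i$ such that $g-P_i$ and its gradient have mean zero on $R_i$.

Let $\chi_i$ be a smooth cutoff at scale $r_iN$, equal to $1$ on $NB(y_i,8r_i)$ and supported in $NB(y_i,15r_i)$. The product rule and two applications of the discrete Poincaré inequality give
$$\|\chi_i(g-P_i)\|_N\le C\|\nabla^2g\|_{\ell^2(R_i)}.$$
The cubes $R_i$ have bounded overlap. Hence (3), (13) and Cauchy–Schwarz give
$$\sum_i|\lambda_i(g-P_i)|\le C\sum_i(\operatorname{Var}\lambda_i(X))^{1/2}\|\nabla^2g\|_{\ell^2(R_i)}\le Cn^{-1/2}. \tag{14}$$

To treat the affine parts, let $\nu=\sum_ia_i\,\mathrm{Unif}(R_i)$. By (12),
$$\sum_i|\lambda_i(P_i)|\le Cn^{-1/2}N\,\nu(|\nabla g|).$$
The Green's function $\Gamma$ of $-\Delta_1$ on $\mathbb Z^4$ is $O((1+|v-w|)^{-2})$. Its average over $R_i\times R_{i'}$ is therefore at most $CN^{-2}(r_i+r_{i'}+|y_i-y_{i'}|)^{-2}$. By (6),
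$$\iint\Gamma\,d\nu\,d\nu\le CN^{-2}\iint|x-y|^{-2}\,d\mu\,d\mu\le CN^{-2}.$$
Cauchy–Schwarz for the Dirichlet form of $\Delta_1$ now gives
$$\nu(|\nabla g|)\le CN^{-1}\big\|\nabla|\nabla g|\big\|_{\ell^2}\le CN^{-1}\|\nabla^2g\|_{\ell^2}\le C/N.$$
So $\sum_i|\lambda_i(P_i)|\le Cn^{-1/2}$. With (14) and (3), this proves
$$\operatorname{Var}\Big(\sum_i\lambda_i(X)\Big)\le C/n. \tag{15}$$

*Step 4: the cross term.* Since $G_{Q_j}\ge-C$, (11) gives
$$\operatorname{Cov}(\Phi(x_j),\mu^N(X))=\Pi u(x_j)=u(x_j)-G_{Q_j}\mu^N(x_j)\le1+C/n.$$
Put $Z=\sum_jw_j\Phi(x_j)$, so that $Z-\mu^N(X)=\sum_i\lambda_i(X)$. By Lemma 7 and (15),
$$\operatorname{Var}Z=2\operatorname{Cov}(Z,\mu^N(X))-\|u\|_N^2+\operatorname{Var}\Big(\sum_i\lambda_i(X)\Big)\le\kappa+\frac Cn.\qquad∎$$

### 6.4. Proof of Proposition 10

Put
$$\bar M_i=M(nr_i,N/n),\qquad t=\kappa^{-1}\sum_ia_i\bar M_i.$$
By (S1), $t$ equals the right side of (9) up to $O(1)$. In particular $t\asymp n$.

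Condition on all the fields $\Psi_j$. Let $x_j$ minimize $\Psi_j$ on $S_j$, and put $M_j=-\Psi_j(x_j)$. Choose weights by Lemma 11.

On $\Omega$ we have $\Phi(x_j)\ge M_j$ for every $j$. Since $\Phi$ is independent of the $\Psi_j$, the exponential Chebyshev inequality gives
$$
\begin{aligned}
\mathbb P(\Omega\mid\Psi)&\le\exp\Big(-t\sum_jw_jM_j+\frac{t^2}2\Big(\kappa+\frac Cn\Big)\Big)\\
&\le\exp\Big(-\frac{\kappa t^2}2+Cn+\sum_{i,e}ta_i(\bar M_i-M_{ie})_+\Big).
\end{aligned}
$$

The variables $(\bar M_i-M_{ie})_+$ are independent. By (1) and Lemma 8(b), they have uniformly Gaussian tails. Since $ta_i\le C$ by (10), Jensen's inequality gives
$$\mathbb E\,e^{ta_i(\bar M_i-M_{ie})_+}\le e^{Cta_i}.$$
Finally, $\sum_{i,e}ta_i=8\kappa t=O(n)$. Therefore $\mathbb P(\Omega)\le e^{-\kappa t^2/2+Cn}$, and $t_N\ge t-C$. This proves (9). ∎

### 6.5. Proof of Theorems 1 and 2(a)

For fixed $a>0$, direct expansion gives
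$$\frac{M(n^a,N/n)^2}{2n}=4n-\Big(\frac{19}2-4\sqrt3\,a\Big)\log n-\sqrt3\log\log n+O(1),$$
and
$$\frac{m_4(Nn^{-1/4})^2}{2n}=4n-\frac72\log n+O(1).$$
For every wall, Propositions 9 and 10 give
$$M(n^{1/2},N/n)-C\le t_N\le m_4(Nn^{-1/4})+C.$$
For a regular wall they give $t_N=M(n^{2/3},N/n)+O(1)$. Since $-\log\mathbb P(\Omega)=\kappa t_N^2/2$, both statements follow. ∎

## 7. Proof of Theorem 3

The concentration bound follows from (1) and (5), and $\max_Dh>1$ is Lemma 5. It remains to estimate $f=\mathbb E^+X$.

*Step 1: an energy estimate.* Take $t=\sqrt8\,n+O(\log n)$ from Proposition 9(i). Let $\mathbb Q$ be the law of $tu+X$ given $X\in\mathcal K_t$. It is supported in $\Omega$ and has mean $tu$. By Proposition 9 and Theorem 1, its relative entropy satisfies
$$\operatorname{Ent}(\mathbb Q\mid\mathbb P^+)=\tfrac12t^2\|u\|_N^2-\log\mathbb P(X\in\mathcal K_t)+\log\mathbb P(\Omega)\le Cn\log n.$$
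Put $g=tu-f$. The entropy inequality applied to $\langle g,X-f\rangle_N$, together with (5), gives $\|g\|_N^2\le\operatorname{Ent}(\mathbb Q\mid\mathbb P^+)+\frac12\|g\|_N^2$. Thus
$$\|f-tu\|_N\le C\sqrt{n\log n}. \tag{16}$$

*Step 2: the force exerted by the wall.* Put $\rho=G_N^{-1}f$. Integration by parts in the coordinate $X_v$ shows that $\rho(v)=0$ for $v\notin D_N$. For $v\in D_N$, it shows that $\rho(v)$ is the $\mathbb P^+$-density of $X_v$ at $0+$. In particular $\rho\ge0$.

We claim that for $v\in D_N$,
$$f(v)\ge\sqrt8\,n\quad\Longrightarrow\quad\rho(v)\le CN^{-4}. \tag{17}$$
In this case (5) gives
$$\mathbb P^+(X_v\le1)\le\exp\Big(-\frac{(\sqrt8\,n-1)^2}{2n+C}\Big)\le CN^{-4}.$$
The density of $X_v$ under $\mathbb P^+$ is log-concave, being a marginal of a log-concave density. By concentration it is at least $cn^{-1/2}$ at some point of $[1,\infty)$. It is therefore at least $\min(\rho(v),cn^{-1/2})$ throughout $[0,1]$. This proves (17).

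*Step 3: localization.* Put $s=\sqrt n\log n$ and $L=\lfloor N/n\rfloor$. For $v$ in the bulk, let $Q_v$ be the cube of half-side $L$ centred at $v$, and let $\Pi_v$ be biharmonic replacement in $Q_v$. Then
$$f(v)-tu(v)=\Pi_v(f-tu)(v)+G_{Q_v}\rho(v)-t\,G_{Q_v}\mu^N(v).$$

By (1),
$$\operatorname{Var}\Pi_vX(v)=G_N(v,v)-G_{Q_v}(v,v)\le\log n+C.$$
So the first term is $O(s)$, by (3) and (16). The last term is $O(t/n^2)$, by (1) and the bound $\mu(B(x,r))\le Cr^2$.

For the middle term, take a cutoff $\chi$ at scale $L$, with $0\le\chi\le1$, $\chi=1$ on $Q_v$ and $\|\chi\|_N\le C$. Since $\rho\ge0$,
$$\rho(Q_v)\le\langle\chi,f-tu\rangle_N+t\mu^N(\chi)\le Cs.$$
Using (1) once more, and Lemma 7, we obtain
$$f(v)=\sqrt8\,n\,h(v/N)+U(v)+O(s), \tag{18}$$
where
$$U(v)=\sum_w\log_+\Big(\frac L{1+|v-w|}\Big)\rho(w)\ge0.$$

*Step 4: bounding $U$.* Let $B=\{w\in D_N:f(w)\le\sqrt8\,n\}$. Since $h\ge1$ on $D$, (18) gives $U\le Cs$ on $B$.

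Now let $v$ be any bulk site. By (17), the sites outside $B$ contribute at most $CN^{-4}L^4\le C$ to $U(v)$. If $B$ is nonempty, let $w_0\in B$ be nearest to $v$. Then $|w_0-w|\le2|v-w|$ for all $w\in B$. So the sites of $B$ contribute at most
$$U(w_0)+(\log2)\,\rho(Q_v)\le Cs.$$

Hence $U=O(s)$ throughout the bulk. Substituting in (18) and multiplying by $\sqrt\gamma$ proves Theorem 3. ∎
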